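\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fn}{\mathfrak{n}}

\begin{document}

\title[Bubbling in the energy-critical Gross--Pitaevskii equation]{Bubbling of smooth solutions to the energy-critical Gross--Pitaevskii equation with a harmonic potential}
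\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Schwartz solutions of the focusing energy-critical Gross--Pitaevskii equation in three dimensions can concentrate the Aubin--Talenti profile, in infinite time as well as in finite time. The solutions of the first kind are global and bounded in the energy space, while their amplitude and all their higher Sobolev norms grow exponentially. The solutions of the second kind blow up with amplitude $(T-t)^{-k}$, where $k$ is any positive integer, and they also exist without the potential. In both cases the far field is governed by the harmonic oscillator with a point interaction. The exponential growth comes from a resonance between two eigenvalues of this operator and a small standing wave.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the focusing Gross--Pitaevskii equation in a harmonic trap,
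\begin{equation}\label{GP}
i\partial_t w=\cH w-|w|^4w,\qquad \cH:=-\Delta+|x|^2,\qquad x\in\R^3 .
\end{equation}
The flow conserves the mass $\|w\|_{L^2}^2$ and the energy $\int(|\nabla w|^2+|x|^2|w|^2-\frac13|w|^6)\,dx$, and the quintic power is energy-critical. Compactness in the energy space is lost along the Aubin--Talenti solutions, or bubbles,
\begin{equation}\label{bubble}
B_q(x):=\frac{q}{(|q|^4+\frac13|x|^2)^{1/2}},\qquad q\in\C\setminus\{0\},
\end{equation}
which satisfy $\Delta B_q+|B_q|^4B_q=0$. The bubble $B_q$ has amplitude $|q|^{-1}$ and width $|q|^2$. We write $W:=B_1$.

The role of bubbles in the stationary problem is well understood. Positive standing waves $e^{-i\lambda t}u(x)$ of \eqref{GP} exist for $\lambda\in(1,3)$ and concentrate as $\lambda\to1$, see \cite{Selem,PWW}. In dimensions $d>4$, Pelinovsky and Sobieszek \cite{PS} showed that a ground state of large amplitude consists of a bubble in the near field and a confluent hypergeometric function in the far field. They used the shooting method developed for supercritical powers in \cite{BFPS}. In these works the width of the bubble is a parameter along a curve of equilibria. It is natural to ask whether the flow itself can drive the width to zero.

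Without the potential, radial solutions below the threshold given by $W$ scatter \cite{KM}, and the radial threshold solutions are classified in \cite{DM}. The theory below the threshold with a harmonic potential is studied in \cite{Jao}. Above the threshold and without the potential, Ortoleva and Perelman \cite{OP} found three-dimensional solutions whose width is a small power of $t$ as $t\to\infty$, and Schmid \cite{Schmid} obtained a continuum of concentration rates in finite time. These solutions are constructed in Sobolev spaces of finite order. Two-bubble solutions exist in dimensions $d\geq 6$ \cite{Jendrej,JLX}.

In a trap, concentration in infinite time is also an instance of Bourgain's problem on the growth of Sobolev norms in the absence of dispersive decay \cite{Bourgain}. For the cubic equation on $\mathbb{T}^2$, large finite growth was proven in \cite{CKSTT}. Very recently, Chen obtained unbounded orbits in the defocusing case \cite{Chen1} and concentration at a logarithmic rate in the focusing case \cite{Chen2}. For the cubic equation with a harmonic potential in two and three dimensions, polynomial upper bounds are proven in \cite{PTV,SZZ}. Growing solutions of oscillators perturbed by a time-dependent potential are constructed in \cite{FR,Chabert}.

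Our aim is to show that the autonomous equation \eqref{GP} concentrates bubbles from Schwartz data, both in infinite and in finite time. To our knowledge, the first result gives the first smooth solutions of an unforced, trapped Gross--Pitaevskii equation with exponentially growing Sobolev norms. The second result seems to be new for smooth data even when the potential is absent.

The mechanism is as follows. Outside its core, the bubble equals $\sqrt3\,q/|x|+\mathcal{O}(|q|^5|x|^{-3})$, and this expansion has no constant term. The far field therefore evolves under the self-adjoint realization $A$ of $\cH$ whose domain allows a singularity $1/|x|$ but no constant term at the origin. The coefficient of the singularity dictates the width of the bubble. The bubble collapses in finite time if this coefficient has a zero, and in infinite time if the coefficient decays. Since $e^{-itA}$ is periodic, decay requires a background. We use the small standing wave $e^{-i\lambda t}v(x)$ that bifurcates from the eigenvalue $9$ of $\cH$:
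\begin{equation}\label{v}
v=\delta v_0+\mathcal{O}(\delta^5),\qquad \lambda=9-\delta^4\int v_0^6\,dx+\mathcal{O}(\delta^8),\qquad v_0:=\sqrt8\,\pi^{-3/4}x_1x_2x_3e^{-|x|^2/2}.
\end{equation}

The main results are stated with the following notation:
\begin{itemize}
\item $f\lesssim g$ means $f\leq Cg$, $f\asymp g$ means $f\lesssim g\lesssim f$, and $f\sim g$ means $f/g\to1$;
\item $\Sigma^m$ is the space with the norm $\|f\|_m:=\|\cH^{m/2}f\|_{L^2}$, so that $\Sigma^1$ is the energy space and $\mathcal{S}=\bigcap_m\Sigma^m$ is the Schwartz class;
\item $r:=|x|$, and $0\le\chi\le1$ is a smooth radial function equal to $1$ for $r\leq1$ and to $0$ for $r\geq2$.
\end{itemize}

\begin{theorem}\label{th-infinite}
For every sufficiently small $\delta>0$, there exist $\kappa>0$, a solution $w\in C^\infty([0,\infty),\mathcal{S})$ of \eqref{GP}, and a smooth function $q$ with $|q(t)|\asymp e^{-\kappa t}$, such that
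\begin{equation}\label{main-1}
\big\|e^{i\lambda t}w(t)-v-\chi B_{q(t)}\big\|_{\Sigma^1\cap L^\infty}\lesssim e^{-\kappa t}.
\end{equation}
The solution is bounded in $\Sigma^1$, and for every $s>1$,
\begin{equation}\label{growth-1}
\|w(t)\|_{L^\infty}\asymp e^{\kappa t},\qquad \|w(t)\|_{H^s}\asymp e^{2\kappa(s-1)t},\qquad t\geq0 .
\end{equation}
The rate satisfies $\kappa\sim\kappa_0\delta^4$ as $\delta\to0$, where $\kappa_0>0$ is given by \eqref{kappa0}.
\end{theorem}

\begin{theorem}\label{th-finite}
For every integer $k\geq1$, there exist $T>0$, a radial solution $w\in C^\infty([0,T),\mathcal{S})$ of \eqref{GP}, a smooth function $q(t)\sim(T-t)^k$, and $w_*\in\Sigma^1$, such that
\begin{equation}\label{main-2}
w(t)-\chi B_{q(t)}\to w_*\quad\mbox{in }\Sigma^1\quad\mbox{as }t\to T .
\end{equation}
Moreover, for every $s>1$,
\begin{equation}\label{growth-2}
\|w(t)\|_{L^\infty}\sim(T-t)^{-k},\qquad \|w(t)\|_{H^s}\asymp(T-t)^{-2k(s-1)}\qquad\mbox{as }t\to T.
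\end{equation}
The same statement holds for $i\partial_tw+\Delta w+|w|^4w=0$, with $\Sigma^1$ and $\mathcal{S}$ replaced by $H^1$ and $\bigcap_mH^m$.
\end{theorem}

\begin{remark}
By \eqref{main-1}, the solutions of Theorem \ref{th-infinite} have mass $\mathcal{O}(\delta^2)$, and their energy exceeds the threshold $\int(|\nabla W|^2-\frac13W^6)\,dx$ by $\mathcal{O}(\delta^2)$. Thus, polynomial bounds like those of \cite{PTV,SZZ} fail for global solutions of \eqref{GP} that are bounded in the energy space, and they fail arbitrarily close to the threshold.
\end{remark}

\begin{remark}
The radial eigenvalues of $A$ are $1,5,9,13,\dots$. They are the values of $\lambda$ for which the far-field profile of \cite{PS}, namely $e^{-r^2/2}\mathfrak{U}(r^2;\frac{3-\lambda}4,\frac32)$ with the Tricomi function $\mathfrak{U}$, has no constant term at $r=0$. The eigenvalue $1$ is the point where the ground states concentrate. Theorem \ref{th-infinite} comes from the resonance $5+13=2\cdot9$.
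\end{remark}

\begin{remark}
The rates \eqref{growth-2} coincide with those predicted in \cite{FHV} and realized in \cite{dPMWZZ} for the quintic heat equation in three dimensions. That equation also has bubbles concentrating at an exponential rate in bounded domains \cite{AdP}. For \eqref{GP}, conservation of mass prevents a bubble from concentrating on a zero background. The solutions constructed here are special, and we do not address their stability.
\end{remark}

The two theorems are proven together. Section \ref{sec-2} collects preliminary results and exhibits the decaying mode. Sections \ref{sec-3} and \ref{sec-4} solve the linear problems in the near and far fields. Section \ref{sec-5} matches them and produces an approximate solution of infinite order, which is corrected to an exact solution in Section \ref{sec-6}. The use of an approximation of high order follows \cite{OP}, the backward compactness argument goes back to \cite{Merle}, and the correction of the energy by a localized virial is taken from \cite{RS,Jendrej}. The new ingredients are the decaying mode, an iteration that keeps all derivatives, and a coercivity estimate adapted to the point interaction.

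\section{Preliminary results}\label{sec-2}

Let $F(z):=|z|^4z$, so that $F'(z)g=3|z|^4g+2|z|^2z^2\bar g$. We use the real inner product $\langle f,g\rangle:={\rm Re}\int f\bar g\,dx$, for which multiplication by $F'(z)$ is self-adjoint. We also write $\langle x\rangle:=(1+r^2)^{1/2}$ and $f_\eps(x):=\eps^{-1/2}f(x/\eps)$. If $q=\sqrt\eps e^{i\theta}$, then $B_q=e^{i\theta}W_\eps$.

A function is called \emph{symmetric} if it is invariant under permutations of the coordinates and under simultaneous sign changes of two coordinates. Radial functions and $v_0$ are symmetric. A symmetric function contains no spherical harmonics of degree one. From now on, all function spaces consist of symmetric functions.

Let $L_0:=-\Delta-F'(W)$ and $Q(h):=\langle L_0h,h\rangle$. We use two known facts.
\begin{itemize}
\item The form $Q$ on $\dot H^1$ is a compact perturbation of $\|\nabla h\|_{L^2}^2$ with Morse index one. Its kernel in the symmetric class is spanned over $\R$ by $Z:=\frac12W+x\cdot\nabla W$ and $iW$ \cite[Appendix D]{Rey}.
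\item There exist $e_0>0$ and nonzero radial $\cY^\pm\in\mathcal{S}$ such that $L_0\cY^\pm=\pm e_0i\cY^\pm$ \cite[Section 5]{DM}.
\end{itemize}
We have $Q(\cY^\pm)=0$, and the plane spanned by $\cY^\pm$ meets the kernel trivially. Since the index is one, $Q$ cannot vanish on this plane. Hence $\langle i\cY^+,\cY^-\rangle\neq0$ and $Q$ is indefinite on the plane. Consequently, $Q$ is coercive modulo its kernel on the $Q$-orthogonal complement $\{\langle i\cY^\pm,h\rangle=0\}$. It follows that for every $h\in\dot H^1$ there is $z\in{\rm span}\{Z,iW\}$ such that
\begin{equation}\label{coercive}
c\|\nabla(h-z)\|_{L^2}^2\leq Q(h)+C\sum_\pm\langle i\cY^\pm,h\rangle^2,
\end{equation}
where $c,C>0$ are absolute constants.

Next, we define the oscillator with a point interaction \cite{AGHH,BERW} by
\[
D(A):=\Big\{p\frac{\sqrt3\,\chi}{r}+\varphi:\ p\in\C,\ \varphi\in\Sigma^2,\ \varphi(0)=0\Big\},\qquad A\psi:=\cH\psi\ \mbox{ for }x\neq0 .
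\]
On functions with zero spherical means, $A$ coincides with $\cH$. On radial functions, the map $\psi\mapsto r\psi$ turns $A$ into $-\partial_r^2+r^2$ with the Neumann condition at $r=0$. Thus $A$ is self-adjoint and bounded below, its resolvent is compact, and its graph norm is equivalent to $|p|+\|\varphi\|_2$. Its normalized radial eigenfunctions are
\[
G_n:=\frac{h_n(r)}{\sqrt{2\pi}\,r},\qquad AG_n=(2n+1)G_n,\qquad n=0,2,4,\dots,
\]
where $h_n=(2^nn!\sqrt\pi)^{-1/2}H_ne^{-r^2/2}$ are the Hermite functions. All other eigenfunctions that are even in $x$ have eigenvalues in $3+4\mathbb{N}$.

The eigenvalue $9$ of $\cH$ is simple on the symmetric functions that are odd in each coordinate. Bifurcation from a simple eigenvalue in $\Sigma^2$ gives the real solution \eqref{v} of $(\cH-\lambda)v=v^5$ in this class, and $v\in\mathcal{S}$ by elliptic regularity. Note that $v(0)=0$, $\nabla v(0)=0$, and $v^4$ is even.

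\begin{proposition}\label{prop-mode}
For every sufficiently small $\delta>0$, the equation $i\partial_t\psi=(A-\lambda)\psi-F'(v)\psi$ has a solution
\[
\psi_0=e^{-i\Omega t}\xi_1+e^{i\bar\Omega t}\bar\xi_2,\qquad \xi_1,\xi_2\in D(A),
\]
where $\kappa:=-{\rm Im}\,\Omega\sim\kappa_0\delta^4$ as $\delta\to0$. The coefficient $q_0(t)$ of $\sqrt3/r$ in $\psi_0(t)$ satisfies $|q_0(t)|\asymp e^{-\kappa t}$.
\end{proposition}

\begin{proof}
Let $A_1:=A-\lambda-3v^4$. We solve the eigenvalue problem
\[
\begin{pmatrix}A_1&-2v^4\\2v^4&-A_1\end{pmatrix}\begin{pmatrix}\xi_1\\ \xi_2\end{pmatrix}=\Omega\begin{pmatrix}\xi_1\\ \xi_2\end{pmatrix}
\]
in the class of even functions. At $\delta=0$ the operator is self-adjoint, and $\Omega=4$ is an isolated double eigenvalue with eigenvectors $(G_6,0)$ and $(0,G_2)$. The perturbation is bounded. Its compression to this eigenspace is $\delta^4M+\mathcal{O}(\delta^8)$, where
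\[
M=\begin{pmatrix}I-3I_{66}&-2I_{26}\\2I_{26}&-I+3I_{22}\end{pmatrix},\qquad I:=\int v_0^6\,dx,\qquad I_{jl}:=\int v_0^4G_jG_l\,dx .
\]
The mean of $(x_1x_2x_3)^4$ over the unit sphere is $1/5005$. Hence
\[
I=\frac{512}{3^{3/2}\pi^3}\Big(\frac5{72}\Big)^3,\qquad I_{jl}=I_*\frac{[H_jH_l]}{\sqrt{2^jj!\,2^ll!}},\qquad I_*:=\frac1{351\sqrt3\,\pi^3},
\]
where $[\,\cdot\,]$ is the average with the weight $r^{12}e^{-3r^2}$, so that $[r^{2n}]=13\cdot15\cdots(11+2n)/6^n$. For $H_2=4r^2-2$ and $H_6=64r^6-480r^4+720r^2-120$, we obtain
\[
I=\frac{1625}{81}I_*,\qquad I_{22}=7I_*,\qquad I_{66}=\frac{1969}{729}I_*,\qquad I_{26}=-\frac{89\sqrt{10}}{81}I_* .
\]
Therefore
\[
D:=I-\tfrac32(I_{22}+I_{66})=\frac{1339}{243}I_*<\frac{534\sqrt{10}}{243}I_*=2|I_{26}|.
\]
The matrix $M$ has the simple eigenvalues $\frac12{\rm tr}M\pm i\kappa_0$, where
\begin{equation}\label{kappa0}
\kappa_0:=\sqrt{4I_{26}^2-D^2}=\frac{\sqrt{1058639}}{243}\,I_* .
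\end{equation}
Since $|D\pm i\kappa_0|=2|I_{26}|$, the two components of each eigenvector have equal modulus.

By first-order perturbation theory, there is an eigenvalue $\Omega$ with ${\rm Im}\,\Omega\sim-\kappa_0\delta^4$. Its eigenvector converges in $L^2$ to $(c_1G_6,c_2G_2)$ with $|c_1|=|c_2|=1$, and the eigenvalue equation gives convergence in the graph norm. Thus the moduli of the singular coefficients of $\xi_1$ and $\xi_2$ have the limiting ratio $|h_6(0)/h_2(0)|=\sqrt{5/8}\neq1$. Hence $e^{\kappa t}|q_0(t)|$ is bounded above and away from zero.
\end{proof}

We treat the two theorems as two cases, with a terminal time $t_*$, a length $\ell$ of the far field, and a small quantity $\sigma$.
\begin{itemize}
\item {\bf Case I.} $t_*=\infty$, $\ell=1$, and $\sigma=e^{-\kappa t}$. Here $v,\lambda,\kappa$ are as above and $\delta$ is fixed.
\item {\bf Case II.} $t_*=0$, $\ell=(|t|+r^2)^{1/2}$, and $\sigma=\ell^{2\kappa}$ with $\kappa:=k-\frac14$. Here $v=0$ and $\lambda=0$.
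\end{itemize}
The values of $\ell$ and $\sigma$ at $x=0$ are denoted by $\ell_0(t)$ and $\sigma_0(t)$. The bubble will have width comparable to $\sigma_0^2\ell_0$. All functions are considered for $t<t_*$ close to $t_*$.

Let $\rho:=(\sigma^4+r^2/\ell^2)^{1/2}$. A smooth function $f$ belongs to $S^{\gamma,a}$ if
\begin{equation}\label{class}
|\partial_t^j\partial_x^\mu f|\leq C_{j,\mu,n}\,\ell^{-2j}(\ell\rho)^{-|\mu|}\sigma^\gamma\rho^a\langle x\rangle^{-n}\qquad\mbox{for all }j,\mu,n.
\end{equation}
In Case II we also require that $f$ is radial and vanishes for $r\geq2$, so that $\sigma\lesssim1$ in both cases. The indices add under multiplication, and the classes increase when $\gamma$ or $a$ decreases. Since $\rho\geq\sigma^2$,
\begin{equation}\label{trade}
S^{\gamma,a}\subset S^{\gamma-2c,\,a+c},\qquad c\geq0 .
\end{equation}
For functions supported in $r\lesssim\sigma_0^2\ell_0$, the inclusion \eqref{trade} holds for all real $c$. For functions supported in $r\gtrsim\ell_0$, the index $a$ is irrelevant.

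Profiles and residuals will belong, respectively, to
\[
\cP^{\gamma,a}:=\ell^{-1/2}S^{\gamma,a},\qquad \cR^{\gamma,a}:=\ell^{-5/2}S^{\gamma,a}.
\]
A product of five profiles is a residual. The operators $\partial_t$, $r^2-\lambda$, and $F'(v)$ map $\cP^{\gamma,a}$ to $\cR^{\gamma,a}$, whereas $\Delta$ maps it to $\cR^{\gamma,a-2}$.

A scalar function $p(t)$ belongs to $\cC^\gamma$ if $|p^{(j)}|\lesssim\ell_0^{1/2-2j}\sigma_0^\gamma$ for all $j$. We call $q\in\cC^1$ \emph{admissible} if $|q|\asymp\ell_0^{1/2}\sigma_0$. For such $q$,
\[
\cB_q:=\chi(x/\ell_0)B_{q(t)}(x)\in\cP^{1,-1}.
\]

\section{Solutions in the near field}\label{sec-3}

The linearization at the bubble removes the part of a residual that is large near the origin.

\begin{lemma}\label{lem-near}
Fix $\gamma>0$ and an admissible $q$. For every $f\in\cR^{\gamma,-3/2}$, there exists $\psi\in\cP^{\gamma,1/2}$ such that
\[
f+\Delta\psi+F'(\cB_q)\psi\in\cR^{\gamma,0}.
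\]
\end{lemma}

\begin{proof}
For $a\in(0,1)$, the Newton potential
\[
(Ng)(y):=\frac1{4\pi}\int\Big(\frac1{|y-z|}-\frac1{|z|}\Big)g(z)\,dz
\]
maps $\langle y\rangle^{a-2}L^\infty$ boundedly to $\langle y\rangle^aL^\infty$ and to $C^1_{\rm loc}$. It satisfies $-\Delta Ng=g$ and $(Ng)(0)=0$. Since $F'(W)=\mathcal{O}(\langle y\rangle^{-4})$, the operator $NF'(W)$ is compact on the continuous functions in $\langle y\rangle^{1/2}L^\infty$.

Suppose that $u=NF'(W)u$. Then $L_0u=0$ and $u(0)=0$, so the radial part of $u$ vanishes by uniqueness for the radial differential equation. There is no component of degree one. A component of degree $l\geq2$ grows more slowly than $|y|^l$, hence it decays like $|y|^{-l-1}$. It then belongs to the kernel of $Q$ in $\dot H^1$ and vanishes. Thus $u=0$.

By the Fredholm alternative, $K:=(1-NF'(W))^{-1}N$ is a right inverse of $L_0$. It preserves radial symmetry. Interior estimates on balls of radius $\frac12\langle y\rangle$ show that $K$ maps functions with $|\partial^\mu g|\lesssim\langle y\rangle^{-3/2-|\mu|}$ for all $\mu$ continuously to functions with $|\partial^\mu Kg|\lesssim\langle y\rangle^{1/2-|\mu|}$ for all $\mu$.

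Write $q=\sqrt\eps e^{i\theta}$ and set
\[
g(t,y):=\eps^2e^{-i\theta}\chi(\eps y/\ell_0)f(t,\eps y),\qquad \psi(t,x):=e^{i\theta}\chi(x/\ell_0)(Kg)(t,x/\eps).
\]
For $r\leq2\ell_0$ we have $\ell\asymp\ell_0$ and $\rho\asymp\sigma_0^2\langle x/\eps\rangle$. Hence $|g|\lesssim\ell_0^{-1/2}\sigma_0^{\gamma+1}\langle y\rangle^{-3/2}$. This bound persists under $\ell_0^2\partial_t$ and $\langle y\rangle\nabla_y$, because $q$ is admissible. It follows that $\psi\in\cP^{\gamma,1/2}$. The function $f+\Delta\psi+F'(\cB_q)\psi\in\cR^{\gamma,-3/2}$ vanishes for $r\leq\ell_0$, so it belongs to $\cR^{\gamma,0}$.
\end{proof}

\section{Solutions in the far field}\label{sec-4}

We denote by $\dot\cP^{\gamma,a}$ and $\dot\cR^{\gamma,a}$ the classes of functions on $\{x\neq0\}$ obtained by replacing $\rho$ with $r/\ell$ in \eqref{class}. Note that $\cR^{\gamma,0}\subset\dot\cR^{\gamma,0}$. A \emph{wave of order $\gamma$} is a function
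\[
\psi=p(t)\Gamma+\varphi,\qquad \Gamma:=\frac{\sqrt3\,\chi(x/\ell_0)}{r},\qquad p\in\cC^\gamma,\qquad\varphi\in\dot\cP^{\gamma,3/4}.
\]
The operator
\[
\cD:=i\partial_t-\cH+\lambda+F'(v)
\]
is applied to waves pointwise for $x\neq0$.

\begin{lemma}\label{lem-far}
{\rm(a)} Fix $0<\gamma'<\gamma$. For every $f\in\dot\cR^{\gamma,0}$, there exists a wave $\psi$ of order $\gamma'$ such that $\cD\psi-f\in\dot\cR^{\gamma+1,0}$.

{\rm(b)} There exists a wave $\psi_0=q_0\Gamma+\varphi_0$ of order $1$ such that $q_0$ is admissible and $\cD\psi_0\in\dot\cR^{2,0}$. In Case II, $q_0(t)\sim|t|^k$.
\end{lemma}

\begin{proof}
We extend $f$ to all $t<t_*$ by a cutoff in time.

\medskip
{\bf Case I.} Consider the equation
\begin{equation}\label{far-ode}
\partial_t\psi=\cG\psi-if,\qquad \cG:=-iA_1+\mathcal{K},\qquad \mathcal{K}\psi:=2iv^4\bar\psi,
\end{equation}
on the real Hilbert space $L^2$. We claim that $e^{t\cG}-e^{-itA_1}$ is compact.

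Choose $c$ such that $A_1+c\geq1$. The operator $X:=\int_0^\infty e^{-\tau(A_1+c)}v^4e^{-\tau(A_1+c)}d\tau$ is compact, and $v^4=A_1X+XA_1+2cX$ on $D(A)$. Hence
\[
\int_0^te^{it'A_1}v^4e^{it'A_1}dt'=-i\big(e^{itA_1}Xe^{itA_1}-X\big)+2c\int_0^te^{it'A_1}Xe^{it'A_1}dt'
\]
is compact and norm continuous in $t$. Since $A_1$ commutes with complex conjugation, the same is true for $D_1(t):=\int_0^te^{-i(t-t')A_1}\mathcal{K}e^{-it'A_1}dt'$. The claim follows from
\[
e^{t\cG}=e^{-itA_1}+D_1(t)+\int_0^te^{(t-t')\cG}\mathcal{K}D_1(t')\,dt' .
\]

The complexification of $e^{\cG}$ is thus an invertible compact perturbation of a unitary operator. By the analytic Fredholm theorem, its spectrum in the open unit disk is discrete. After a slight increase of $\gamma'$, the circle of radius $e^{-\kappa\gamma'}$ avoids the spectrum. Let $\Pi$ be the spectral projection for the interior of this circle. Then
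\[
\psi(t):=\int_{-\infty}^te^{(t-t')\cG}\Pi(-if(t'))\,dt'-\int_t^\infty e^{(t-t')\cG}(1-\Pi)(-if(t'))\,dt'
\]
solves \eqref{far-ode}. This formula is a convolution in time, so $\|\partial_t^j\psi\|_{L^2}\lesssim\sigma^{\gamma'}$ for all $j$. By \eqref{far-ode}, the same bounds hold in the graph norm of $A$. Hence $\cD\psi=f$ and $\psi=p\Gamma+\varphi$, where $p\in\cC^{\gamma'}$, $\|\partial_t^j\varphi\|_2\lesssim\sigma^{\gamma'}$, and $\varphi(t,0)=0$.

For $r<1$ we have
\[
-\Delta\varphi=i\partial_t\psi+(\lambda-r^2+F'(v))\psi-f .
\]
The right side and its time derivatives are $\mathcal{O}(\sigma^{\gamma'}/r)$. The embedding $W^{2,12/5}\subset C^{3/4}$ gives $|\partial_t^j\varphi|\lesssim\sigma^{\gamma'}r^{3/4}$. The bounds on spatial derivatives on bounded sets follow from interior estimates on balls of radius $r/2$, by induction on $|\mu|$ for all $j$ at once. Finally, the equation for $\cH((1-\chi)\partial_t^j\psi)$ shows by induction on $m$ that $\|(1-\chi)\partial_t^j\psi\|_m\lesssim\sigma^{\gamma'}$ for all $j$ and $m$. This proves (a). The same regularity argument, applied to the solution in Proposition \ref{prop-mode}, proves (b).

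\medskip
{\bf Case II.} After a slight increase of $\gamma'$, the number $\nu:=2\kappa\gamma'+\frac12$ is not an integer. The even function $g(t,r):=|r|f(t,|r|)$, $r\in\R$, satisfies $|\partial_t^j\partial_r^lg|\lesssim\ell^{\nu-2-2j}|r|^{-l}$ for $r\ne0$. We look for an even solution of
\begin{equation}\label{1D}
i\partial_t\Phi+\partial_r^2\Phi=g .
\end{equation}
A dyadic partition of unity in $\ell$ gives $g=\sum_{n\geq n_0}2^{-n(\nu-2)}g_n(4^nt,2^nr)$. The functions $g_n$ are supported in $\frac12\leq\ell\leq2$, and their time derivatives are bounded uniformly in $n$.

Let $\Phi_n$ solve \eqref{1D} for $t<0$ with the source $g_n$, and with $\Phi_n=0$ for $t\leq-4$. All time derivatives of $\Phi_n$ are bounded in $L^2(\R)$, hence in $H^2(\R)$ by the equation. The same holds for $r^m\Phi_n$ by induction on $m$, because the commutator $[\partial_r^2,r^m]\Phi_n$ is controlled by the previous steps. In the region $\ell<\frac12$ the equation is homogeneous, so $\Phi_n$ is smooth there up to $t=0$. All these bounds are uniform in $n$.

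Assign degree two to $t$ and degree one to $r$. Let $P_n$ consist of the terms of degree less than $\nu$ in the Taylor series of $\Phi_n$ at the origin. It is even in $r$ and solves the homogeneous equation. For $l\leq2$ and all $j$,
\[
|\partial_t^j\partial_r^l(\Phi_n-P_n)|\lesssim\ell^{-2j-l}\min\{\ell^{\lceil\nu\rceil},\ell^{\lfloor\nu\rfloor}\}.
\]
Since $\lfloor\nu\rfloor<\nu<\lceil\nu\rceil$, the series $\Phi:=\sum_n2^{-n\nu}(\Phi_n-P_n)(4^nt,2^nr)$ converges to a solution of \eqref{1D} with $|\partial_t^j\partial_r^l\Phi|\lesssim\ell^{\nu-2j-l}$ for $l\leq2$. The equation then gives $|\partial_t^j\partial_r^l\Phi|\lesssim\ell^{\nu-2-2j}|r|^{2-l}$ for $l\geq2$. As $\partial_r\Phi(t,0)=0$, the function $\psi:=\chi(x)\Phi/r$ is a wave of order $\gamma'$, with $p=\Phi(t,0)/\sqrt3$.

The difference $\cD\psi-f$ is the sum of $-r^2\psi$ and of terms supported in $1\leq r\leq2$. It belongs to $\dot\cR^{\gamma'+2/\kappa,0}$. The loss $\gamma-\gamma'$ can be made arbitrarily small, so finitely many repetitions prove (a).

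For (b), let $\Phi$ be the multiple of the polynomial $e^{it\partial_r^2}r^{2k}$ for which $\Phi(t,0)=\sqrt3(-t)^k$. Then $\chi\Phi/r$ is a wave of order $1$, and $\cD(\chi\Phi/r)\in\dot\cR^{1+2/\kappa,0}$. It remains to subtract the wave given by (a) with some $\gamma'>1$.
\end{proof}

\begin{remark}
In Case II, each dyadic piece is solved forward in time, and the vanishing at the origin is restored by polynomials. The singularity at $(t,x)=(0,0)$ therefore sends no waves into the past. This is why Theorem \ref{th-finite} holds with Schwartz data.
\end{remark}

\section{Matching solutions}\label{sec-5}

The function $w=e^{-i\lambda t}U$ solves \eqref{GP} if and only if the residual
\[
\cE(U):=i\partial_tU-(\cH-\lambda)U+F(U)
\]
vanishes. We consider profiles of the form
\begin{equation}\label{ansatz}
U=v+\cB_q+R,\qquad q\mbox{ admissible},\qquad R\in\cP^{1,3/4}.
\end{equation}

\begin{proposition}\label{prop-approx}
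There exists a profile \eqref{ansatz} such that $q\sim q_0$ as $t\to t_*$ and $\|\cE(U)\|_m\lesssim\sigma_0^N$ for all $m$ and $N$.
\end{proposition}

\begin{proof}
Let $\eta:=1-\chi(x/(\sigma_0^2\ell_0))$. Multiplication by $\eta$ maps the dotted classes into the undotted ones. Since $\cE(v)=0$, we have
\begin{equation}\label{split}
\cE(U)=\eta\cD(q\Gamma)+\cD R+\mathcal{T}(q)+\cN(\cB_q,R),
\end{equation}
where
\begin{align*}
\mathcal{T}(q)&:=\cD\cB_q+F(\cB_q)-\eta\cD(q\Gamma),\\
\cN(\cB,R)&:=F(v+\cB+R)-F(v)-F'(v)(\cB+R)-F(\cB).
\end{align*}

\medskip
{\bf The term $\mathcal{T}$.} For $r\leq\ell_0$, the identities $\Delta B_q+F(B_q)=0$ and $\Delta r^{-1}=0$ give
\[
\mathcal{T}(q)=(\cD-\Delta)B_q-\eta(\cD-\Delta)(\sqrt3q/r).
\]
For $r\leq2\sigma_0^2\ell_0$, both terms obey the bounds of $\cR^{1,-1}$, which are the same there as those of $\cR^{5,-3}$. For $r\geq2\sigma_0^2\ell_0$, we have $\eta=1$, and
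\[
\cB_q-q\Gamma=q\Gamma\big[(1+3|q|^4r^{-2})^{-1/2}-1\big]
\]
obeys the bounds of $\cP^{5,-3}$. For $\ell_0\leq r\leq2\ell_0$, we have $\rho\asymp1$ and $\mathcal{T}(q)=\cD(\cB_q-q\Gamma)+F(\cB_q)$. Altogether,
\[
\mathcal{T}(q)\in\cR^{5,-3}\subset\cR^{2,-3/2}.
\]
If $p\in\cC^\gamma$ with $\gamma>1$, then $q+\vartheta p$ is admissible uniformly in $\vartheta\in[0,1]$. Differentiation in $\vartheta$ improves each of the above bounds by the factor $\sigma_0^{\gamma-1}$. Hence
\begin{equation}\label{T-diff}
\cB_{q+p}-\cB_q\in\cP^{\gamma,-1},\qquad \mathcal{T}(q+p)-\mathcal{T}(q)\in\cR^{\gamma+1,-3/2}.
\end{equation}

\medskip
{\bf The term $\cN$.} Recall that $v\in\cP^{0,2}$, $\cB_q\in\cP^{1,-1}$, and $R\in\cP^{1,3/4}$. Up to complex conjugation of the factors, $\cN$ is a sum of monomials $\cB^jR^lv^{5-j-l}$ with $j\leq4$ and $j+l\geq2$. Those with $j\leq3$ belong to $\cR^{2,-3/2}$. The remaining ones are $\cB^4v\in\cR^{4,-2}$ and $\cB^4R\in\cR^{5,-13/4}$. By \eqref{trade},
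\[
\cN(\cB_q,R)\in\cR^{3/2,-3/2}.
\]
If $p\in\cC^\gamma$ and $R'\in\cP^{\gamma,3/4}$ with $\gamma>1$, then multilinearity and \eqref{T-diff} give
\begin{equation}\label{N-diff}
\cN(\cB_{q+p},R+R')-\cN(\cB_q,R)\in\cR^{\gamma+1/2,-3/2}.
\end{equation}
Similarly, for quartic monomials,
\begin{equation}\label{quartic}
\cB^jR^lv^{4-j-l}\in\ell^{-2}S^{0,-1/4}\qquad\mbox{if }j\leq3,
\end{equation}
where the worst term is $\cB^3R\in\ell^{-2}S^{4,-9/4}$.

\medskip
{\bf The iteration.} If $\varphi\in\dot\cP^{\gamma,3/4}$, then the commutator $[\cD,\eta]\varphi\in\cR^{\gamma,-5/4}$ is supported in $r\leq2\sigma_0^2\ell_0$. Hence
\begin{equation}\label{comm}
[\cD,\eta]\varphi\in\cR^{\gamma+1/2,-3/2}.
\end{equation}
We start from $q=q_0$ and $R=\eta\varphi_0$, given by Lemma \ref{lem-far}(b). By \eqref{split} and the above estimates, the residual belongs to $\cR^{3/2,-3/2}$.

Suppose that $f:=\cE(U)\in\cR^{\gamma,-3/2}$ with $\gamma\geq\frac32$. Let $\psi$ be given by Lemma \ref{lem-near}. Since $\psi\in\cP^{\gamma,1/2}\subset\cP^{\gamma-1/2,3/4}$, the profile $U+\psi$ has the form \eqref{ansatz}. Its residual is
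\begin{align*}
f_1={}&\big[f+\Delta\psi+F'(\cB_q)\psi\big]+(i\partial_t-r^2+\lambda)\psi\\
&+\big[F(U+\psi)-F(U)-F'(\cB_q)\psi\big].
\end{align*}
The last bracket belongs to $\cR^{\gamma,1/4}$ by \eqref{quartic}. Hence $f_1\in\cR^{\gamma,0}$.

Next, we apply Lemma \ref{lem-far}(a) to $-f_1$ with $\gamma'=\gamma-\frac14>1$. This gives a wave $p\Gamma+\varphi$. We add $p$ to $q$ and $\eta\varphi$ to $R+\psi$. By \eqref{split}, \eqref{T-diff}, \eqref{N-diff}, and \eqref{comm}, the new residual equals
\[
(1-\eta)f_1+\eta\big(f_1+\cD(p\Gamma+\varphi)\big)
\]
modulo $\cR^{\gamma'+1/2,-3/2}$. It therefore belongs to $\cR^{\gamma+1/4,-3/2}$.

Each cycle gains $\frac14$ in the order of the residual, and the orders of the corrections tend to infinity. We sum them by Borel's method. Namely, we multiply the $n$th corrections of $R$ and $q$ by $\chi(\sigma/\delta_n)$ and $\chi(\sigma_0/\delta_n)$, respectively, where $\delta_n\to0$ sufficiently fast. The result is a profile \eqref{ansatz} with $q-q_0\in\cC^{5/4}$, whose residual belongs to $\cR^{\gamma,0}$ for every $\gamma$. This completes the proof in Case I.

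In Case II, all derivatives of the residual are now $\mathcal{O}(\ell^N)$ for every $N$. Let $\mathcal{Z}$ be the class of radial functions supported in $r\leq2$ with this property. The derivatives of $U$ are bounded by negative powers of $\ell$, so multiplication by $U$ preserves $\mathcal{Z}$. If $\cE(U)\in t^n\mathcal{Z}$, then $\psi:=i\int_0^t\cE(U)\,dt'$ belongs to $t^{n+1}\mathcal{Z}$, and so does $\cE(U+\psi)$. Since $\mathcal{Z}\subset\cP^{1,3/4}$, a second Borel summation, now in $t$, gives a profile \eqref{ansatz} whose residual vanishes to infinite order on $\{t=0\}$.
\end{proof}

\section{Persistence of the matched solution: the proof of Theorems \ref{th-infinite} and \ref{th-finite}}\label{sec-6}

Fix $U$ from Proposition \ref{prop-approx}. Until the last step of the proof, we write $\ell$ and $\sigma$ for $\ell_0(t)$ and $\sigma_0(t)$. Let $\tau:=t$ in Case I and $\tau:=-\log|t|$ in Case II. In both cases,
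\[
\ell\leq1,\qquad dt=\ell^2d\tau,\qquad\sigma=e^{-\kappa\tau}.
\]
Write $q=\sqrt\eps e^{i\theta}$ and $\beta:=\dot\eps/\eps$, where the dot stands for $d/dt$. Then
\[
\eps\asymp\sigma^2\ell,\qquad|\beta|+|\dot\theta|\lesssim\ell^{-2},\qquad|\dot\beta|+|\ddot\theta|\lesssim\ell^{-4}.
\]
With $\tilde U:=e^{-i\theta}U$, the function $w=e^{-i\lambda t}(U+e^{i\theta}g)$ solves \eqref{GP} if and only if
\begin{equation}\label{g-eq}
i\partial_tg=L(t)g-\mathcal{M}(g)-e^{-i\theta}\cE(U),
\end{equation}
where $\mathcal{M}(g):=F(\tilde U+g)-F(\tilde U)-F'(\tilde U)g$ and
\[
L(t):=\cH-F'(W_\eps)+V,\qquad V:=\dot\theta-\lambda+F'(W_\eps)-F'(\tilde U).
\]
It follows from \eqref{quartic} that
\begin{equation}\label{V}
\ell^2|V|+\ell^4|\partial_tV|\lesssim1+(\ell/r)^{1/4}.
\end{equation}

For $T<T'<t_*$, we study the linear problem
\begin{equation}\label{linear}
i\partial_tg=L(t)g+f\quad\mbox{on }[T,T'],\qquad g(T')\in\R\,\cY^-_{\eps(T')},
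\end{equation}
with $f\in C([T,T'],\Sigma^3)$. We set
\[
\alpha_\pm(t):=\eps^{-2}\langle i\cY^\pm_\eps,g(t)\rangle,\qquad \|g\|_{m,N}:=\sup_{t\in[T,T']}\sigma^{-N}\|g(t)\|_m .
\]
The natural time scale of the bubble is $\eps^2$. The next lemma shows that only the modes $\alpha_\pm$ can grow on this scale.

\begin{lemma}\label{lem-energy}
There exist $N_0$ and $C$ with the following property. For every $N\geq N_0$ and every $T$ sufficiently close to $t_*$, depending on $N$, all solutions of \eqref{linear} satisfy
\[
\|g\|_{1,N-1}\leq C\big(\sigma(T)^{-N}|\alpha_+(T)|+\|f\|_{1,N+1}\big).
\]
\end{lemma}

\begin{proof}
Let $\chi_1,\chi_2$ be smooth functions of $r/\ell$ such that $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ for $r\leq\ell$, and $\chi_1=0$ for $r\geq2\ell$. Let $h:=\chi_1g$ and $Q_\eps(h):=\langle(-\Delta-F'(W_\eps))h,h\rangle$. We measure $g$ by
\begin{align*}
\fn^2:={}&\int\Big(\min\{1,r^2\ell^{-2}\}|\nabla g|^2+\big(r^2+\ell^{-2}+\ell^{-3/2}r^{-1/2}\big)|g|^2\Big)dx\\
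&+\sigma^2\|\nabla g\|_{L^2}^2+|Q_\eps(h)| .
\end{align*}
The weights in the integral allow a singularity $1/r$. With $\Lambda:=x\cdot\nabla+\frac32$, we have by \eqref{V}
\begin{equation}\label{n-controls}
\sigma\|g\|_1+\ell^{-1}\|\Lambda h\|_{L^2}+\ell\|Vg\|_{L^2}\lesssim\fn .
\end{equation}
For a small constant $\vartheta$ and a large constant $M_0$, define
\[
\mathcal{I}:=\langle Lg,g\rangle+\beta\langle i\Lambda h,h\rangle+M_0\ell^{-2}\|\zeta g\|_{L^2}^2,\qquad\zeta:=1-\chi(x/(\vartheta\ell)).
\]

\medskip
{\bf Coercivity.} We claim that
\begin{equation}\label{I-coercive}
c\,\fn^2\leq\mathcal{I}+C(\alpha_+^2+\alpha_-^2).
\end{equation}
By the rescaled inequality \eqref{coercive} and the decay of $\cY^\pm$, we can write $h=z+h'$, where $z=a_1Z_\eps+a_2iW_\eps$ and
\[
c\|\nabla h'\|_{L^2}^2\leq Q_\eps(h)+C\big(\alpha_+^2+\alpha_-^2+\ell^{-2}\|g\|_{L^2}^2\big).
\]
Since $z$ lies in the kernel, $|Q_\eps(h)|=|Q_\eps(h')|\lesssim\|\nabla h'\|_{L^2}^2$. Both $Z$ and $W$ behave like nonzero multiples of $1/r$ at infinity, and $z=-h'$ for $r\geq2\ell$. Therefore
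\[
(a_1^2+a_2^2)\,\eps/\ell\lesssim\|\nabla h'\|_{L^2}^2.
\]
Furthermore, $|z|+r|\nabla z|\lesssim(|a_1|+|a_2|)\sqrt\eps/r$ and $\sigma^2\asymp\eps/\ell$. We use these bounds for $z$ and Hardy's inequality for $h'$ on the ball $r\leq2\ell$. They show that all terms of $\fn^2$, evaluated on $h$ in place of $g$, are $\mathcal{O}(\|\nabla h'\|_{L^2}^2)$.

On the other hand, the localization formula gives
\[
\langle(\cH-F'(W_\eps))g,g\rangle\geq Q_\eps(h)+\|\nabla(\chi_2g)\|_{L^2}^2+\|rg\|_{L^2}^2-C\ell^{-2}\|g\|_{L^2}^2 .
\]
By \eqref{n-controls}, the terms $\langle Vg,g\rangle$ and $\beta\langle i\Lambda h,h\rangle$ are $\mathcal{O}(\fn\,\ell^{-1}\|g\|_{L^2})$. Hence
\[
c\,\fn^2\leq\langle Lg,g\rangle+\beta\langle i\Lambda h,h\rangle+C\big(\alpha_+^2+\alpha_-^2+\ell^{-2}\|g\|_{L^2}^2\big).
\]
Since $\ell^{-2}\|g\|_{L^2}^2\leq\ell^{-2}\|\zeta g\|_{L^2}^2+\sqrt{2\vartheta}\,\fn^2$, we obtain \eqref{I-coercive} for suitable $\vartheta$ and $M_0$, which are now fixed.

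\medskip
{\bf Variation of $\mathcal{I}$.} We claim that
\begin{equation}\label{I-derivative}
\Big|\frac{d\mathcal{I}}{d\tau}\Big|\lesssim\fn^2+\sigma^{-1}\fn\|f\|_1 .
\end{equation}
The terms in $d\mathcal{I}/dt$ that contain $f$ are $\mathcal{O}(\ell^{-2}\|g\|_1\|f\|_1)$, which is consistent with \eqref{I-derivative}. We omit them below.

Let $J:=(2+x\cdot\nabla)F'(W_\eps)$, so that $\partial_tF'(W_\eps)=-\beta J$. Since $|J|\lesssim\ell^{-2}$ for $r\geq\ell$, the bound \eqref{V} gives
\[
\frac d{dt}\langle Lg,g\rangle=\beta\langle Jh,h\rangle+\mathcal{O}(\ell^{-2}\fn^2).
\]
Next, $i\partial_th=(-\Delta-F'(W_\eps))h+e$, where $e=(r^2+V)h+[\Delta,\chi_1]g+i(\partial_t\chi_1)g$ satisfies $\|e\|_{L^2}\lesssim\ell^{-1}\fn$. Integration by parts yields
\begin{align*}
\frac d{dt}\langle i\Lambda h,h\rangle&=-2\langle\Lambda h,(-\Delta-F'(W_\eps))h\rangle+\mathcal{O}(\fn^2)\\
&=-2Q_\eps(h)-\langle Jh,h\rangle+\mathcal{O}(\fn^2).
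\end{align*}
The two terms with $J$ cancel in $d\mathcal{I}/dt$. The terms $\beta Q_\eps(h)$ and $\dot\beta\langle i\Lambda h,h\rangle$ are $\mathcal{O}(\ell^{-2}\fn^2)$. On the support of $\zeta$, the potentials $F'(W_\eps)$ and $V$ are $\mathcal{O}(\ell^{-2})$, and the $L^2$ norm of $\nabla g$ is $\mathcal{O}(\fn)$. Hence the derivative of the last term of $\mathcal{I}$ is also $\mathcal{O}(\ell^{-2}\fn^2)$. This proves \eqref{I-derivative}.

\medskip
{\bf The modes $\alpha_\pm$.} The equation for $\cY^\pm$, the bound \eqref{V}, and the Sobolev inequality give
\[
\frac{d\alpha_\pm}{d\tau}=\mp e_0\frac{\ell^2}{\eps^2}\alpha_\pm+\mathcal{O}\big(\sigma^{-1/2}\|g\|_1+\|f\|_1\big),\qquad\frac{\ell^2}{\eps^2}\asymp\sigma^{-4}.
\]
Let $\mathfrak{m}$ and $\mathfrak{a}$ be the suprema of $\sigma^{-N}\fn$ and $\sigma^{-N}(|\alpha_+|+|\alpha_-|)$ over $[T,T']$, and let $\mathfrak{f}:=\|f\|_{1,N+1}$. Take $T$ so close to $t_*$ that $e_0\ell^2/\eps^2\geq2N\kappa$ for $t\geq T$. We integrate the equation for $\sigma^{-N}\alpha_+$ forward from $T$. We integrate the equation for $\sigma^{-N}\alpha_-$ backward from $T'$, where $\alpha_-(T')=0$. This gives
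\[
\mathfrak{a}\lesssim\sigma(T)^{-N}|\alpha_+(T)|+\sigma(T)^{5/2}(\mathfrak{m}+\mathfrak{f}).
\]
Since $\langle i\cY^+,\cY^-\rangle\neq0$, the terminal condition implies $|\mathcal{I}(T')|\lesssim\alpha_+(T')^2$. Integrating \eqref{I-derivative} from $T'$ and using \eqref{I-coercive}, we find
\[
\mathfrak{m}^2\lesssim\mathfrak{a}^2+N^{-1}(\mathfrak{m}^2+\mathfrak{m}\mathfrak{f}).
\]
The implicit constants in the last two bounds do not depend on $N$. For $N$ large and $T$ close to $t_*$, it follows that $\mathfrak{m}\lesssim\sigma(T)^{-N}|\alpha_+(T)|+\mathfrak{f}$. The lemma follows from \eqref{n-controls}.
\end{proof}

\begin{lemma}\label{lem-high}
Fix an odd integer $m\geq3$. There exist $c_m$, $N_m$, and $C_m$ such that for all $N\geq N_m$ and $f\in C([T,T'],\Sigma^m)$, the solutions of \eqref{linear} satisfy
\[
\|g\|_{m,N}\leq C_m\big(\|g\|_{1,N+c_m}+\|f\|_{m,N+c_m}\big).
\]
\end{lemma}

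\begin{proof}
In this proof, $c$ denotes exponents that depend only on $m$ and $\kappa$. The difference $L-\cH$ is a multiplication operator. Together with its time derivative, it has norm $\mathcal{O}(\sigma^{-c})$ on $\Sigma^l$ for $|l|\leq m$.

Let $m=2j+1$ and $E_m:=\langle L(iL)^jg,(iL)^jg\rangle$. This form would be conserved if $L$ were independent of time and $f=0$. Each term of $E_m-\|g\|_m^2$ contains at most $m-1$ factors $\cH$, and so does each term of the explicit time derivative of the form. These terms are $\mathcal{O}(\sigma^{-c}\|g\|_{m-1}^2)$. By interpolation,
\[
\big|E_m-\|g\|_m^2\big|\leq\tfrac12\|g\|_m^2+C\sigma^{-c}\|g\|_1^2,\qquad
\Big|\frac{dE_m}{d\tau}\Big|\lesssim\|g\|_m^2+\sigma^{-c}\big(\|g\|_1^2+\|f\|_m^2\big).
\]
The terminal condition gives $\|g(T')\|_m\lesssim\sigma(T')^{-c}\|g(T')\|_1$. We integrate from $T'$ as in Lemma \ref{lem-energy}. The term $\|g\|_m^2$ contributes $\mathcal{O}(N^{-1}\|g\|_{m,N}^2)$, which is absorbed for large $N$.
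\end{proof}

We can now prove the two theorems.

\medskip
{\bf Solutions on $[T,T']$.} Add the condition $\alpha_+(T)=0$ to \eqref{linear}. The value $\alpha_+(T)$ is an affine function of the real coefficient in $g(T')$. By Lemma \ref{lem-energy} with $f=0$, this function is not constant. Hence the problem has a unique solution. By Lemmas \ref{lem-energy} and \ref{lem-high}, there is a fixed $c>0$ such that
\[
\|g\|_{3,N}\lesssim\|f\|_{3,N+c}
\]
for large $N$ and for $T$ close to $t_*$, uniformly in $T'$. The space $\Sigma^3$ is an algebra. After increasing $c$, we have on its unit ball
\[
\|\mathcal{M}(g_1)-\mathcal{M}(g_2)\|_3\lesssim\sigma^{-c}(\|g_1\|_3+\|g_2\|_3)\|g_1-g_2\|_3 .
\]
Fix a large $N>2c$, and then fix $T$ close to $t_*$. By Proposition \ref{prop-approx} and the contraction principle, for every $T'\in(T,t_*)$ there is a solution of \eqref{g-eq} with the above boundary conditions and with $\|g\|_{3,N}\leq1$. Since $g(T')\in\mathcal{S}$, persistence of regularity shows that $g\in C([T,T'],\mathcal{S})$. In Case II, $g$ is radial.

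\medskip
{\bf Passage to the limit.} All bounds in this step are uniform in $T'$. If $\|g\|_{3,N}\lesssim1$, then the source $f$ in \eqref{g-eq} satisfies $\|f\|_{3,2N-c}\lesssim1$. We apply the two lemmas from a later initial time, which is independent of $T'$ and at which $\alpha_+$ is bounded. This gives $\|g\|_{3,2N-2c}\lesssim1$. Hence $\|g\|_{3,N}\lesssim1$ for every $N$.

For odd $m>3$, the tame product estimate gives $\|\mathcal{M}(g)\|_m\lesssim\sigma^{-c'}\|g\|_3\|g\|_m$ with some $c'=c'(m)$. The factor $\|g\|_3$ decays faster than any power of $\sigma$. This term is therefore absorbed in Lemma \ref{lem-high} on an interval $[T_m,T']$, where $T_m$ is independent of $T'$. Thus $\|g(t)\|_m\lesssim\sigma^N$ on $[T_m,T']$ for every $N$.

By the Arzel\`a--Ascoli theorem, a sequence of these solutions with $T'\to t_*$ converges to a solution $g$ of \eqref{g-eq} on $[T,t_*)$. The limit is bounded in $\Sigma^3\subset L^\infty$, and it belongs to $\Sigma^m$ for $t\geq T_m$. Persistence of regularity and the equation give
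\begin{equation}\label{g-final}
g\in C^\infty([T,t_*),\mathcal{S}),\qquad\|g(t)\|_m\lesssim\sigma^N\quad\mbox{for all }m,N .
\end{equation}

\medskip
{\bf Asymptotics.} We return to the notation of Section \ref{sec-2}. The exact solution satisfies
\[
e^{i\lambda t}w=v+\cB_q+R+e^{i\theta}g,
\]
and the definition of $\cP^{1,3/4}$ gives
\begin{equation}\label{R-final}
|\partial_x^\mu R|\lesssim\ell^{-5/4}\sigma\,(\ell\rho)^{3/4-|\mu|}\langle x\rangle^{-n},\qquad\ell\rho\gtrsim\eps+r .
\end{equation}
In Case I, $\ell^{-5/4}\sigma=e^{-\kappa t}$, so \eqref{g-final} and \eqref{R-final} imply \eqref{main-1}. In Case II, $\ell^{-5/4}\sigma=\ell^{2k-7/4}$ is bounded, so $|R|\lesssim1$ and $|\nabla R|\lesssim r^{-1/4}$. The function $R$ is smooth up to $t=0$ for $x\neq0$, hence it converges in $\Sigma^1$ by dominated convergence. Since $\eps/\ell_0\to0$, we also have $\cB_q-\chi B_q\to0$ in $\Sigma^1$. This implies \eqref{main-2}.

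In both cases, $\|w\|_{L^\infty}=|q|^{-1}+\mathcal{O}(1)$. By \eqref{bubble}, \eqref{g-final}, and \eqref{R-final}, we have $\|w\|_m\lesssim\eps^{1-m}$ for all integers $m\geq1$. Interpolation gives $\|w\|_{H^s}\lesssim\eps^{1-s}$ for $s>1$. The rescaled functions $\sqrt\eps\,e^{i(\lambda t-\theta)}w(t,\eps\,\cdot)$ converge weakly to $W$ in $\dot H^1$, so that
\[
\liminf_{t\to t_*}\eps^{s-1}\|w(t)\|_{\dot H^s}\geq\|W\|_{\dot H^s}>0 .
\]
Since $\eps=|q|^2\sim|q_0|^2$, we obtain \eqref{growth-1} and \eqref{growth-2}. A time translation and a constant phase move the initial time to zero.

Finally, to remove the potential in Case II, we take $\cH=-\Delta+1$ and $\lambda=1$. Then $\Sigma^m=H^m$, and $e^{i\lambda t}w$ solves the equation without a potential. The term $-r^2\psi$ in the proof of Lemma \ref{lem-far} disappears, the potential $r^2$ is replaced by $1$ elsewhere, and the limit $T'\to t_*$ is taken locally in space. The remaining arguments are unchanged. This completes the proof of Theorems \ref{th-infinite} and \ref{th-finite}.

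\begin{thebibliography}{99}

\bibitem{AdP} G. Ageno and M. del Pino, Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains, Math. Ann. {\bf 391} (2025).

\bibitem{AGHH} S. Albeverio, F. Gesztesy, R. H{\o}egh-Krohn, and H. Holden, {\em Solvable Models in Quantum Mechanics}, Springer, New York, 1988.

\bibitem{BFPS} P. Bizo\'n, F. Ficek, D.E. Pelinovsky, and S. Sobieszek, Ground state in the energy super-critical Gross--Pitaevskii equation with a harmonic potential, Nonlinear Anal. {\bf 210} (2021), 112358.

\bibitem{Bourgain} J. Bourgain, Problems in Hamiltonian PDE's, Geom. Funct. Anal., Special Volume (2000), 32--56.

\bibitem{BERW} T. Busch, B.-G. Englert, K. Rza\.zewski, and M. Wilkens, Two cold atoms in a harmonic trap, Found. Phys. {\bf 28} (1998), 549--559.

\bibitem{Chabert} M. Chabert, A weakly turbulent solution to the cubic nonlinear harmonic oscillator on $\R^2$ perturbed by a real smooth potential decaying to zero at infinity, arXiv:2306.11524.

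\bibitem{Chen1} X. Chen, Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus, arXiv:2611.24906.

\bibitem{Chen2} X. Chen, Logarithmic concentration for the focusing cubic Schr\"odinger equation on the two-dimensional torus, arXiv:2610.00241.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, Invent. Math. {\bf 181} (2010), 39--113.

\bibitem{dPMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang, and Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, preprint (2020).

\bibitem{DM} T. Duyckaerts and F. Merle, Dynamic of threshold solutions for energy-critical NLS, Geom. Funct. Anal. {\bf 18} (2009), 1787--1840.

\bibitem{FR} E. Faou and P. Rapha\"el, On weakly turbulent solutions to the perturbed linear harmonic oscillator, arXiv:2006.08206.

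\bibitem{FHV} S. Filippas, M.A. Herrero, and J.J.L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, Proc. R. Soc. Lond. A {\bf 456} (2000), 2957--2982.

\bibitem{Selem} F. Hadj Selem, Radial solutions with prescribed numbers of zeros for the nonlinear Schr\"odinger equation with harmonic potential, Nonlinearity {\bf 24} (2011), 1795--1819.

\bibitem{Jao} C. Jao, The energy-critical quantum harmonic oscillator, Comm. Partial Differential Equations {\bf 41} (2016), 79--133.

\bibitem{Jendrej} J. Jendrej, Construction of two-bubble solutions for the energy-critical NLS, Anal. PDE {\bf 10} (2017), 1923--1959.

\bibitem{JLX} J. Jendrej, X. Li, and G. Xu, Construction of two-bubble solutions for the energy-critical NLS in dimension 6, preprint (2025).

\bibitem{KM} C.E. Kenig and F. Merle, Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case, Invent. Math. {\bf 166} (2006), 645--675.

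\bibitem{Merle} F. Merle, Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity, Comm. Math. Phys. {\bf 129} (1990), 223--240.

\bibitem{OP} C. Ortoleva and G. Perelman, Nondispersive vanishing and blow up at infinity for the energy critical nonlinear Schr\"odinger equation in $\R^3$, St. Petersburg Math. J. {\bf 25} (2014), 271--294.

\bibitem{PS} D.E. Pelinovsky and S. Sobieszek, Ground state of the Gross--Pitaevskii equation with a harmonic potential in the energy-critical case, arXiv:2302.03865.

\bibitem{PWW} D.E. Pelinovsky, J. Wei, and Y. Wu, Positive solutions of the Gross--Pitaevskii equation for energy critical and supercritical nonlinearities, arXiv:2207.10145.

\bibitem{PTV} F. Planchon, N. Tzvetkov, and N. Visciglia, Growth of Sobolev norms for 2d NLS with harmonic potential, Rev. Mat. Iberoam. {\bf 39} (2023), 1405--1436.

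\bibitem{RS} P. Rapha\"el and J. Szeftel, Existence and uniqueness of minimal blow-up solutions to an inhomogeneous mass critical NLS, J. Amer. Math. Soc. {\bf 24} (2011), 471--546.

\bibitem{Rey} O. Rey, The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent, J. Funct. Anal. {\bf 89} (1990), 1--52.

\bibitem{Schmid} T. Schmid, Blow up dynamics for the 3D energy-critical nonlinear Schr\"odinger equation, preprint (2023).

\bibitem{SZZ} Y. Song, R. Zhang, and J. Zheng, On growth of Sobolev norms for cubic Schr\"odinger equation with harmonic potential in dimensions $d=2,3$, arXiv:2506.17731.

\end{thebibliography}

\end{document}
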